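# Bounded Widom factors in the complex plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Chebyshev polynomials of every planar continuum $K$ have norm at most $55\,(\operatorname{cap}K)^n$, which solves a problem of Pommerenke from 1972. More generally, a non-polar compact set in $\mathbb C$ has bounded Widom factors if and only if it satisfies the Parreau–Widom condition. Necessity is proved by extending the determinant–entropy method of Alpan and Zinchenko from the line to the plane. Sufficiency rests on a two-curve inequality for Cauchy transforms and a variational enlargement of the set.

## 1. Introduction

Let $K\subset\mathbb C$ be compact with $\operatorname{cap}K>0$. Let $M_n(K)$ be the least supremum norm on $K$ of a monic polynomial of degree $n$. The *Widom factors* are
$$W_n(K)=M_n(K)/(\operatorname{cap}K)^n\ge1 .$$
Let $\omega$ be the equilibrium measure of $K$, let $\Omega$ be the unbounded component of $\mathbb C\setminus K$, and let
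$$g(z)=g_K(z)=\int\log|z-\zeta|\,d\omega(\zeta)-\log\operatorname{cap}K\qquad(z\in\mathbb C)$$
be the Green function. Put $K_t=K\cup\{g\le t\}$, let $\nu_K(t)$ be the number of components of $K_t$, and define (with $\sup\emptyset=0$)
$$\tau_j(K)=\sup\{t>0:\nu_K(t)>j\},\qquad PW(K)=\sum_{j\ge1}\tau_j(K)=\int_0^\infty(\nu_K(t)-1)\,dt .$$
The *Parreau–Widom condition* is $PW(K)<\infty$ [18]. If $K$ is regular, the nonzero $\tau_j$ are the critical values of $g$ in $\Omega$, in decreasing order and with multiplicity. Thus $PW(K)$ is then the usual sum of critical values.

### Three problems and the best previous results

**A. Are the Widom factors of every continuum bounded?** This is Pommerenke's problem [12, Problem 4.4]; see also [15, Problem 5.1]. For sets with finitely many components it is Open Problem 3.1 of [8].

Boundedness was known for smooth curves and arcs (Widom [17]), for certain piecewise Dini-smooth sets (Totik–Varga [16]), and for quasiconformal curves and arcs (Andrievskii [2], Andrievskii–Nazarov [3]). For a general finite union of continua, the best bound was Andrievskii's $W_n=O(\log n)$ [2].

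**B. Does $PW(K)<\infty$ imply bounded Widom factors?** Christiansen, Simon and Zinchenko proved $W_n\le2e^{PW(K)}$ for regular $K\subset\mathbb R$ and asked about the plane [5], [7, §5]. Dukes and Zinchenko [9] treated semi-regular real sets.

**C. Do bounded Widom factors imply $PW(K)<\infty$?** For regular real sets this was proved in [6] under a genericity assumption, and in general by Alpan and Zinchenko [1]. In the plane, Bayraktar [4] proved unboundedness for hyperbolic Julia sets of dimension less than one. His paper of December 2026 records B and C as open.

### New results

All three questions have the answer yes.

**Theorem 1.** If $K$ is a nondegenerate continuum, then $W_n(K)\le55$ for all $n$.

**Theorem 2.** Let $K\subset\mathbb C$ be compact and non-polar.

(a) For each $\varepsilon>0$ there is $C_\varepsilon$, depending only on $\varepsilon$, such that
$$W_n(K)\le C_\varepsilon\exp\Big((1+\varepsilon)\sum_{j=1}^n\tau_j(K)\Big)\qquad(n\ge1).$$

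(b) $\limsup_{n\to\infty} W_n(K)\le55\,e^{PW(K)}$.

**Theorem 3.** For every non-polar compact $K\subset\mathbb C$,
$$\ell(K):=\liminf_{N\to\infty}\frac1N\sum_{n<N}\log W_n(K)\ \ge\ \tfrac12PW(K).$$
If $K$ is regular, the same holds for the smaller factors $W_{2,n}(K)$ defined with the $L^2(\omega)$ norm.

**Corollary 4.** A non-polar compact set $K\subset\mathbb C$ has bounded Widom factors if and only if $PW(K)<\infty$. More precisely,
$$e^{PW(K)/2}\le\limsup_{n\to\infty} W_n(K)\le55\,e^{PW(K)}.$$
For regular $K$, the condition is also equivalent to $\sup_nW_{2,n}(K)<\infty$.

In particular, every non-polar compact set with finitely many components has bounded Widom factors. A polynomial Julia set has bounded Widom factors exactly when it is connected, since otherwise $PW=\infty$ (see [4]).

**Corollary 5.** If $K$ is a continuum of capacity one and $z_1,\dots,z_n\in K$, then $\prod_{i\ne j}|z_i-z_j|\le55^{2(n-1)}n^n$.

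To see this, write the Vandermonde determinant in the basis of Chebyshev polynomials and apply Hadamard's inequality. This removes the logarithm from Pommerenke's bound $(C\log n)^nn^n$ [11].

**Sharpness.** The constant 55 cannot be replaced by a number below 4. The star $\{z:z^{n+1}\in[0,1]\}$ has $M_n=1$ and capacity $4^{-1/(n+1)}$.

For $K=\{|z^2-1|\le r\}$ with $r<1$, we have $e^{PW}=r^{-1/2}$, $W_{2k}=1$ and $W_{2k+1}\le\sqrt{1+r}\,e^{PW}$. Theorem 3 then forces $\limsup W_n\ge e^{PW}$. Letting $r\to0$ shows that the coefficients of $PW$ in Theorems 2(b) and 3 are optimal. We do not decide whether one can take $\varepsilon=0$ in Theorem 2(a); compare [15, Problem 5.2].

**Method.** The key idea of [1] is to average over the degree. Heine's formula turns the product of the first $N$ extremal norms into a multiple integral. Jensen's inequality bounds this integral below by the entropy of $\omega$, which controls $PW$. Section 6 carries this out on level curves of $g$, with circular unitary ensembles in place of the equal-mass cells of [1].

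The harmonic function that identifies the entropy with $PW$, given in (3) below, also drives the upper bounds in Sections 3–5.

## 2. Preliminaries

We use standard potential theory as in [14].

**Level sets.** For $t\ge0$, the set $K_t$ is compact. It has Green function $(g-t)^+$, capacity $e^t\operatorname{cap}K$, and equilibrium measure $\omega_t=\frac1{2\pi}\Delta(g-t)^+$. Hence $\tau_j(K_t)=(\tau_j(K)-t)^+$. As noted in [7], the Bernstein–Walsh inequality $|P|\le\|P\|_Ke^{ng}$ gives
$$W_n(K_t)\le W_n(K).\tag{1}$$

By the minimum principle, every component of $K_t$ meets $K$. So $\nu_K$ is nonincreasing, equals 1 for large $t$, and is at most the number of components of $K$.

Suppose $K\subset E$ and every component of the compact set $E$ meets $K$. Then $K_t\subset E_t$ and every component of $E_t$ meets $K_t$. Therefore
$$\tau_j(E)\le\tau_j(K)\quad\text{for all }j.\tag{2}$$

Let $K$ be regular and let $t>0$ be a noncritical value. Then $\Gamma_t=\{g=t\}$ consists of $\nu_K(t)$ analytic Jordan curves. The measure $d\omega_t=\frac1{2\pi}|\nabla g||dz|$ on $\Gamma_t$ is the harmonic measure of $\{g>t\}$ at $\infty$. The holomorphic function $\partial g$ has winding number $-1$ on each curve and a simple zero at $\infty$. Hence $g$ has $\nu_K(t)-1$ critical points in $\{g>t\}$, which identifies the $\tau_j$ with the critical values.

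**Systems.** A *system* is a finite union of nondegenerate continua. It is *full* if its complement is connected. A system is regular, and its Green function has finitely many critical points $c$ in $\Omega$. Sums over $c$ always count multiplicity. Let $G$ be the Green function of $\Omega\cup\{\infty\}$, and put
$$b=\sum_cG(\cdot,c),\qquad \Lambda=\log|\nabla g|+g+b .$$
The singularities cancel, and $G(\infty,c)=g(c)$. This gives the classical fact that
$$\Lambda\text{ is harmonic on }\Omega\cup\{\infty\},\qquad\Lambda(\infty)=PW(K)-\log\operatorname{cap}K.\tag{3}$$

For a nondegenerate continuum $C$,
$$\operatorname{diam}C\le4\operatorname{cap}C,\qquad g_C(z)^2\le\operatorname{dist}(z,C)/\operatorname{cap}C.\tag{4}$$
The second inequality follows by integrating Löwner's bound $|\Psi'(w)|\ge(1-|w|^{-2})\operatorname{cap}C$ for the exterior conformal map $\Psi$ [13].

**Lemma 6.** Let $L$ be a full system whose Green function $g$ has no critical value in $(0,T]$. Then each component $D$ of $\{g<T\}$ is a Jordan domain with analytic boundary, and it contains exactly one component of $L$. Every positive harmonic function $v$ on $D\setminus L$ satisfies
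$$|\nabla v|\le\frac{\pi|\nabla g|}{T\sin(\pi g/T)}\,v.\tag{5}$$

*Proof.* The function $\nu_L$ is constant on $(0,T]$, and $L_t\downarrow L$ as $t\downarrow0$. This gives the first claim.

Thus $D\setminus L$ is conformally an annulus $\{1<|w|<R\}$, on which $g$ is a multiple of $\log|w|$. Its universal cover is the strip $\Sigma_T=\{0<\operatorname{Re}\zeta<T\}$, with $g=\operatorname{Re}\zeta$. By Harnack's inequality, $|\nabla\log v|$ is at most the hyperbolic density. On $\Sigma_T$ this density is $\pi/(T\sin(\pi\operatorname{Re}\zeta/T))$. ∎

## 3. A two-curve inequality and the proof of Theorem 1

In this section $L$ and $T$ are as in Lemma 6, $0<t<T$, and
$$\beta=\frac{\pi(1-t/T)}{\sin(\pi t/T)}.$$

**Lemma 7.** Let $\mu$ be a complex measure on $L$. Put
$$h(z)=\int\frac{d\mu(a)}{z-a},\qquad I(s)=\frac1{2\pi}\int_{\Gamma_s}|h||dz| .$$
Then
$$I(t)\le(e+1)\beta\|\mu\|+e\beta\,I(T).$$

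*Proof.* Fix a component $D$ of $\{g<T\}$. Write $\|f\|_s$ for $\frac1{2\pi}\int|f||dz|$ taken over $\Gamma_s\cap\overline D$.

For $a\in L\cap D$, let $f_a$ map $D$ conformally onto the unit disc with $f_a(a)=0$. Put $G_a=-\log|f_a|$ and $k_a=f_a'/f_a$. The function $k_a$ has no zeros on $\overline D$, and $k_a-(z-a)^{-1}$ is holomorphic on a neighbourhood of $\overline D$ that does not depend on $a$.

On $\partial D$, the measure $\frac1{2\pi}|k_a||dz|$ is harmonic measure at $a$, so $\|k_a\|_T=1$. Since $|k_a|=|\nabla G_a|$, inequality (5) gives
$$\frac1{2\pi}|k_a||dz|\le\beta\,G_a\,\frac{d\omega_t}{T-t}\quad\text{on }\Gamma_t\cap D.\tag{6}$$

The subharmonic function $\psi=(g-t)^+/(T-t)$ vanishes at $a$, equals 1 on $\partial D$, and has Riesz measure $\omega_t/(T-t)$. The Poisson–Jensen formula at $a$ gives $\int_DG_a\,d\omega_t=T-t$. By (6),
$$\|k_a\|_t\le\beta.\tag{7}$$

Next let $f$ be holomorphic on $\overline D$. Fix any $a\in L\cap D$ and put $H=f/k_a$, which is holomorphic on $\overline D$. We use the device from Uchiyama's proof of the Carleson embedding theorem. The function $|H|e^\psi$ is subharmonic, and its Riesz measure is at least $|H|\,\omega_t/(T-t)$. The Poisson–Jensen formula at $a$ therefore gives
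$$\int_DG_a|H|\frac{d\omega_t}{T-t}\le\frac1{2\pi}\int_{\partial D}|H|e^\psi|k_a||dz|=e\|f\|_T .$$
By (6),
$$\|f\|_t\le e\beta\|f\|_T.\tag{8}$$

Now write $h=\int_{L\cap D}k_a\,d\mu(a)+f$. The remainder $f$ extends holomorphically to $\overline D$, and $\|f\|_T\le\|h\|_T+|\mu|(D)$. By (7) and (8),
$$\|h\|_t\le\beta|\mu|(D)+e\beta\big(\|h\|_T+|\mu|(D)\big).$$
Summing over $D$ finishes the proof. ∎

When $h$ vanishes to high order at infinity, the term $I(T)$ can be absorbed into the left side.

**Proposition 8.** Put $q=\exp\big(\max_{\Gamma_T}b-n(T-t)\big)$. If $e\beta q<1$, then
$$W_n(L)\le\frac{(e+1)\beta\,e^{nt}}{1-e\beta q}\,e^{PW(L)}.$$

*Proof.* By the Hahn–Banach theorem, there is a measure $\mu$ on $L$ with $\|\mu\|=1$ that annihilates the polynomials of degree less than $n$ and satisfies $\int z^nd\mu=M_n(L)$. Its Cauchy transform is $h(z)=M_n(L)z^{-n-1}+O(z^{-n-2})$ at infinity.

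By (3), the function
$$u=|h|\,e^{(n+1)g-\Lambda}=\frac{|h|}{|\nabla g|}\,e^{ng-b}$$
is subharmonic on $\Omega\cup\{\infty\}$, and $u(\infty)=W_n(L)e^{-PW(L)}$. Since $b\ge0$,
$$u(\infty)\le\int u\,d\omega_T\le\int u\,d\omega_t\le e^{nt}I(t).$$
We also have $\int u\,d\omega_T\ge\exp(nT-\max_{\Gamma_T}b)\,I(T)$. Hence $I(T)\le qI(t)$, and Lemma 7 gives $I(t)\le(e+1)\beta/(1-e\beta q)$. ∎

**Proof of Theorem 1.** Filling in the bounded complementary components does not change $W_n$, so we may assume that $K$ is full. There are no critical points, so $b=0$ and $PW=0$. Choose
$$e^{nt}=10/3,\qquad T=4t.\tag{9}$$
Then $\beta=3\pi\sqrt2/4<10/3$ and $q=0.027$. Using $e<2.72$,
$$W_n(K)\le\frac{3.72\,(10/3)^2}{1-2.72\cdot0.09}<54.8.\qquad∎$$

## 4. Enlarging the set

To apply Proposition 8 in general, we must remove the low critical points and control $b$ pointwise. One extremal problem achieves both.

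**Proposition 9.** Let $E$ be a system, let $\lambda,A>0$, and put $S=A/\lambda$ and $\theta(x)=x+A\min(x,S)$. There is a full system $L\supset E$, each of whose components meets $E$, with the following properties. Here $g$ and $b$ refer to $L$.

1. $\lambda\log\operatorname{cap}L+PW(L)\le\lambda\log\operatorname{cap}E+\sum_j\theta(\tau_j(E))$.
2. $g$ has no critical value in $(0,S/2]$.
3. $b\le\frac A\pi\tan\frac{\pi g}{S}$ on $\{0<g<S/2\}$.

*Proof.* Let $\mathcal A$ be the class of compact sets $L\supset E$ all of whose components meet $E$. These sets are systems. We minimize
$$J(L)=\lambda\log\operatorname{cap}L+\sum_j\theta(\tau_j(L))$$
over $\mathcal A$.

**Step 1: a minimizer exists.** Each component of a set in $\mathcal A$ contains a component of $E$, so its capacity is at least some fixed $\kappa>0$. A minimizing sequence $L^{(i)}$ has bounded capacities, so by (4) it is uniformly bounded. Pass to a Hausdorff limit $L$. Limits of continua are continua, so $L\in\mathcal A$.

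By (4), $g_{L^{(i)}}^2\le\operatorname{dist}(\cdot,L^{(i)})/\kappa$. On the exterior domain of $L$, every subsequential limit of $g_{L^{(i)}}$ is therefore harmonic, has a logarithmic pole at $\infty$, and vanishes at the boundary. So it equals $g_L$.

It follows that the capacities converge. By Hurwitz's theorem, each critical point of $g_L$ is approximated, with multiplicity, by critical points of $g_{L^{(i)}}$. Since $\theta$ is continuous and nonnegative, $J(L)\le\liminf J(L^{(i)})$.

Thus $L$ is a minimizer, and we may take it full. The inequality $J(L)\le J(E)$ gives property 1.

**Step 2: Hadamard variation.** Let $Z$ be the set of critical points with $g(c)<S$, and put $b_0=\sum_{c\in Z}G(\cdot,c)$. We claim that
$$\limsup_{g(z)\to0+}\frac{b(z)+Ab_0(z)}{g(z)}\le\lambda.\tag{10}$$

By Koebe's theorem, a conformal map of the form $z+O(1)$ at infinity takes the exterior of $L$ onto a domain $\Omega^*$ bounded by finitely many disjoint circles. This map preserves Green functions, critical values and capacity, so we compute in $\Omega^*$. There $g$ is smooth up to the boundary, with inner normal derivative $\partial_{\mathbf n}g>0$.

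Let $v$ be harmonic on $\Omega^*\cup\{\infty\}$ with smooth positive boundary values. For small $\eta>0$, the domain $\{g>\eta v\}$ is $\Omega^*$ with thin boundary collars removed. It corresponds to the exterior of a set $L^\eta\in\mathcal A$. Its Green function is $g-\eta v$, so
$$\log\operatorname{cap}L^\eta=\log\operatorname{cap}L+\eta v(\infty).$$

By Rouché's theorem, the critical points $c_\eta$ of $g-\eta v$ converge, with multiplicity, to the critical points $c$ of $g$. Moreover,
$$|g(c_\eta)-g(c)|\le C|c_\eta-c|\,|\nabla g(c_\eta)|=C\eta\,|c_\eta-c|\,|\nabla v(c_\eta)|=o(\eta).$$
So the new critical values are $g(c)-\eta v(c)+o(\eta)$. From $J(L^\eta)\ge J(L)$ we obtain
$$\sum_cv(c)+A\sum_{c\in Z}v(c)\le\lambda v(\infty).$$

Now $v(c)=\frac1{2\pi}\int_{\partial\Omega^*}v\,\partial_{\mathbf n}G(\cdot,c)\,|dz|$, and the positive boundary values of $v$ are arbitrary. Hence $\partial_{\mathbf n}(b+Ab_0)\le\lambda\,\partial_{\mathbf n}g$ on $\partial\Omega^*$. This proves (10).

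**Step 3: property 2.** We may assume $Z\neq\emptyset$. The argument is modelled on Ahlfors's supporting metrics. On $V=\{0<g<S\}$ consider the metric
$$\frac{\pi|\nabla g|\,|dz|}{S\sin(\pi g/S)} .$$
Let $\tilde g$ be a local harmonic conjugate of $g$. Off $Z$, each branch of $\zeta=g+i\tilde g$ is a local isometry into the hyperbolic strip $\Sigma_S$.

Let $\delta(z)$ be the distance from $z$ to $Z$ in this metric. Put $U=\log\coth(\delta/2)$, with $U=0$ on components of $V$ that miss $Z$. The function $\log\tan\frac{\pi g}{2S}$ is 1-Lipschitz in the metric and tends to $\pm\infty$ at $\partial V$. Consequently closed balls are compact, and $U\to0$ at $\partial V$.

We show that $U$ is subharmonic on $V\setminus Z$. Take $z_0$ with $0<\delta(z_0)<\infty$ and a shortest path from $z_0$ to $Z$. The path meets $Z$ only at its endpoint $c$. Continued along it, $\zeta$ maps the path onto a geodesic segment of $\Sigma_S$.

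For $z$ near $z_0$, the geodesic from $\zeta(z)$ to $\zeta(c)$ lifts to a path from $z$ to $c$. Indeed, $\zeta$ is locally invertible along the original path away from $c$, and near $c$ the function $\zeta-\zeta(c)$ is a power of a local coordinate. So $\delta(z)$ is at most the hyperbolic distance $d$ from $\zeta(z)$ to $\zeta(c)$, with equality at $z_0$.

The Green function of the strip is $G_{\Sigma_S}=\log\coth(d/2)$. Thus the continuous function $U$ dominates the harmonic function $G_{\Sigma_S}(\zeta(z),\zeta(c))$ near $z_0$ and agrees with it at $z_0$. This gives the sub-mean-value inequality at $z_0$.

At a critical point $c$ of multiplicity $r$, we have $\delta\asymp|z-c|^{r+1}$. Since $r+1\le2r$, the function $U-2b_0$ is bounded above near $c$. The maximum principle now gives
$$b_0\ge U/2\ge e^{-\delta}\quad\text{on }V.$$

Let $\tau$ be the smallest critical value. Follow a descending gradient line from a critical point at level $\tau$. It reaches each level $x\in(0,\tau)$ at a point $z_x$, and computing its length gives
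$$b_0(z_x)\ge e^{-\delta(z_x)}\ge\tan\frac{\pi x}{2S}\Big/\tan\frac{\pi\tau}{2S}.$$
By (10), $\limsup_{x\to0}b_0(z_x)/x\le\lambda/A=1/S$. Hence $\tan\frac{\pi\tau}{2S}\ge\frac\pi2>1$, so $\tau>S/2$.

**Step 4: property 3.** We may assume $b\not\equiv0$. Apply (5) to $b$ with $T=S/2$. It shows that along each gradient line, $b/\tan(\pi g/S)$ is a nonincreasing function of $g\in(0,S/2)$. By (10), its limit as $g\to0$ is at most $\lambda S/\pi=A/\pi$. ∎

## 5. Proof of Theorem 2

**Part (a).** We may assume $\varepsilon\le1$. Put
$$\lambda=\frac n{1+\varepsilon},\qquad T=\frac Bn,\qquad t=\frac{\varepsilon T}4 .$$
Then $\beta$ depends only on $\varepsilon$. Fix $B$ so that $e\beta e^{-\varepsilon B/4}<1/2$.

Let $A>2B$, so that $T<S/2$. For any set $L$ given by Proposition 9,
$$\log q\le\frac A\pi\tan\frac{\pi B}{(1+\varepsilon)A}-\Big(1-\frac\varepsilon4\Big)B.$$
As $A\to\infty$, the right side tends to a limit that is at most $-\varepsilon B/4$. Fix $A=A(\varepsilon)$ so large that $e\beta q\le1/2$. Proposition 8 then gives $W_n(L)\le C'_\varepsilon e^{PW(L)}$.

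Since $E\subset L$ and $n=(1+\varepsilon)\lambda$, property 1 yields, for every system $E$,
$$\log M_n(E)\le\log C_\varepsilon'+n\log\operatorname{cap}E+(1+\varepsilon)\sum_j\theta(\tau_j(E)).$$

Put $s=\tau_n(K)$, and let $E$ be the closed $r$-neighbourhood of $K_s$. This is a system, and each of its components meets $K_s$. By (2), $\tau_j(E)\le(\tau_j(K)-s)^+$, which vanishes for $j\ge n$. Since $nAS\le2A^2$,
$$\sum_j\theta(\tau_j(E))\le\sum_{j\le n}\tau_j(K)-ns+2A^2 .$$
As $r\to0$, $\operatorname{cap}E\to e^s\operatorname{cap}K$. Using $M_n(K)\le M_n(E)$, we obtain
$$\log W_n(K)\le\log C'_\varepsilon+4A^2-\varepsilon ns+(1+\varepsilon)\sum_{j\le n}\tau_j(K).$$
This proves (a).

**Part (b).** Assume $PW(K)<\infty$. Let $E^{(n)}$ be a closed $r_n$-neighbourhood of $K$, with $r_n$ so small that $n\log(\operatorname{cap}E^{(n)}/\operatorname{cap}K)\to0$. Apply Proposition 9 to $E^{(n)}$ with $A=1$ and $\lambda=\eta n$, and call the resulting set $L^{(n)}$.

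Choose $t$ and $T$ as in (9). For small $\eta$ we have $T<S/2$ and
$$\max_{\Gamma_T}b\le\tfrac1\pi\tan\big(4\pi\eta\log\tfrac{10}3\big).$$
By the computation after (9), we can fix an absolute $\eta>0$ for which Proposition 8 gives $W_n(L^{(n)})\le55\,e^{PW(L^{(n)})}$.

Put $d_n=n\log(\operatorname{cap}L^{(n)}/\operatorname{cap}K)\ge0$. Then
$$W_n(K)\le55\exp\big(d_n+PW(L^{(n)})\big).\tag{11}$$
By dominated convergence, $\sum_j\min(\tau_j(K),1/(\eta n))\to0$. So property 1 and (2) give
$$\eta d_n+PW(L^{(n)})\le PW(K)+o(1).\tag{12}$$
It suffices to prove
$$\liminf_{n\to\infty} PW(L^{(n)})\ge PW(K).\tag{13}$$
Indeed, (12) then gives $d_n\to0$ and $PW(L^{(n)})\to PW(K)$, and (11) gives (b).

The functions $v_n=g_K-g_{L^{(n)}}$ are nonnegative and superharmonic on $\Omega\cup\{\infty\}$, where $\Omega$ is the exterior domain of $K$. By (12), $v_n(\infty)=d_n/n\to0$. By (4), the sets $L^{(n)}$ are uniformly bounded.

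We claim that $L^{(n)}$ eventually misses each compact subset of $\Omega$. Otherwise, along a subsequence, points $z_n\in L^{(n)}$ converge to some $z\in\Omega$. The component of $L^{(n)}$ through $z_n$ meets $K$, so its capacity is bounded below. By (4), $v_n\ge g_K(z)/2$ on a fixed small disc about $z$ for large $n$. The minimum principle then bounds $v_n(\infty)$ away from zero, a contradiction.

Harnack's inequality now shows that $v_n\to0$ locally uniformly in $\Omega$.

Let $0<s<\tau_j(K)$. Cover $K_s$ by $j+1$ disjoint bounded open sets, each meeting $K_s$. Their boundaries are compact subsets of $\Omega\cap\{g_K>s\}$. For large $n$ these boundaries miss $(L^{(n)})_s$, which contains $K_s$. Hence $\tau_j(L^{(n)})\ge s$. Fatou's lemma gives (13). ∎

## 6. Proof of Theorem 3

### 6.1. The determinant–entropy estimate

The following is the planar form of the argument of Alpan and Zinchenko [1, §3.2].

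**Proposition 10.** Let $E$ be a finite union of disjoint closed Jordan regions with analytic boundaries $\gamma_1,\dots,\gamma_k$. Let $g$ and $\omega$ refer to $E$. Let $X\subset\mathbb C\setminus E$ be finite, let $\eta>0$, and let $P_n$ be the monic orthogonal polynomials of $\rho=\omega+\eta\sum_{x\in X}\delta_x$. Then
$$\liminf_{N\to\infty}\frac1N\sum_{n<N}\log\frac{\|P_n\|_{L^2(\rho)}}{(\operatorname{cap}E)^n}\ge\frac12PW(E)+\sum_{x\in X}g(x).$$

*Proof.* Rescale so that $\operatorname{cap}E=1$. Since $g=b=0$ on $\partial E$, (3) gives the entropy identity
$$\int\log|\nabla g|\,d\omega=PW(E).\tag{14}$$
With $\mathcal V$ the Vandermonde determinant, Heine's formula reads
$$D_N:=\prod_{n<N}\|P_n\|^2_{L^2(\rho)}=\frac1{N!}\int|\mathcal V|^2\,d\rho^{\otimes N}.$$

Put $m_j=\omega(\gamma_j)$. Take copies $\mathbb T_1,\dots,\mathbb T_k$ of the unit circle, each with normalized arc length $d\xi$. Parametrize the curves by diffeomorphisms $z:\mathbb T_j\to\gamma_j$ that carry $m_j\,d\xi$ to $\omega|_{\gamma_j}$.

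Define $R(\xi,\xi')=\log|z(\xi)-z(\xi')|$ for points on different circles, and
$$R(\xi,\xi')=\log\left|\frac{z(\xi)-z(\xi')}{\xi-\xi'}\right|$$
for points on the same circle. The kernel $R$ is continuous, and on $\mathbb T_j$
$$R(\xi,\xi)=\log m_j-\log|\nabla g(z(\xi))|.\tag{15}$$

Choose integers $N_j=Nm_j+O(1)$ with $\sum N_j=N-|X|$. Restrict Heine's integral to configurations with $N_j$ points on $\gamma_j$ and one point at each $x\in X$. This gives
$$D_N\ge c\prod_jm_j^{N_j}\;\mathbb E\,e^{\Phi},\qquad\Phi=\sum_{a\ne a'}R(\xi_a,\xi_{a'})+2\sum_{a}\sum_{x\in X}\log|z(\xi_a)-x|,$$
where $c>0$ does not depend on $N$. Under $\mathbb E$, the groups of points on different circles are independent, and the $N_j$ points on $\mathbb T_j$ have probability density $|\mathcal V|^2/N_j!$.

This is the circular unitary ensemble [10]. Its one-point function is $N_j$. Its two-point function is $N_j^2-N_j\mathcal F_{N_j}(\xi/\xi')$, where $\mathcal F_m(w)=\frac1m\big|\sum_{l<m}w^l\big|^2$ is the Fejér kernel.

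Put $\sigma=\sum_j(N_j/m_j)\,\omega|_{\gamma_j}$. Since $\iint\log|\xi-\xi'|\,d\xi\,d\xi'=0$ on a circle,
$$\mathbb E\Phi=\iint\log|z-w|\,d\sigma\,d\sigma-\sum_jN_j\iint_{\mathbb T_j^2}\mathcal F_{N_j}R\,d\xi\,d\xi'+2\sum_{x\in X}\int\log|z-x|\,d\sigma .$$

The density of $\sigma-N\omega$ with respect to $\omega$ is bounded uniformly in $N$. The potential of $\omega$ is $g$, which vanishes on $E$. So the first term is $O(1)$, and the third is $2N\sum_Xg(x)+O(1)$. By Fejér's theorem, (15) and (14), the second term, with its sign, equals
$$-\sum_jN_j\log m_j+N\cdot PW(E)+o(N).$$
Jensen's inequality $\log\mathbb Ee^\Phi\ge\mathbb E\Phi$ now gives
$$\log D_N\ge N\cdot PW(E)+2N\sum_{x\in X}g(x)+o(N).\qquad∎$$

We have $\|P_n\|_{L^2(\rho)}\le(1+\eta|X|)^{1/2}M_n(E\cup X)$. Letting $\eta\to0$ gives
$$\ell(E\cup X)\ge\tfrac12PW(E)+\sum_{x\in X}g_E(x).\tag{16}$$

### 6.2. Regular sets

Let $K$ be regular, and let $P$ be monic of degree $n$. The function $|P|^2e^{-2ng}$ is subharmonic on $\Omega\cup\{\infty\}$ and continuous up to the boundary. Hence
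$$e^{-2ns}\int|P|^2d\omega_s\le\int|P|^2d\omega ,$$
and so $W_{2,n}(K_s)\le W_{2,n}(K)\le W_n(K)$.

Apply Proposition 10 with $E=K_s$ and $X=\emptyset$, for noncritical $s$. As $s\to0$, we have $PW(K_s)=\sum_j(\tau_j(K)-s)^+\to PW(K)$. This proves both assertions of Theorem 3 for regular sets.

### 6.3. Arbitrary sets

For irregular $K$, the set $K_t$ may have infinitely many components. The next lemma controls those that carry equilibrium measure.

**Lemma 11.** Suppose $K_t$ is the disjoint union of $k\ge2$ compact sets $Y_i$ with $m_i=\omega_t(Y_i)>0$. Then $\ell(K)\ge kt/(4\pi)$.

*Proof.* For $0\le s\le t$, the function $(s-g)^+=\max(g,s)-g$ vanishes off $K_t$. So the compactly supported function $1_{Y_i}(s-g)^+$ has Laplacian $2\pi(\omega_s-\omega)|_{Y_i}$. It follows that $\omega_s(Y_i)=m_i$ for all such $s$, and that
$$\int_{Y_i}\log|z-\zeta|\,d(\omega_s-\omega)(z)=1_{Y_i}(\zeta)\,(s-g(\zeta))^+ .$$
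This identity holds at every $\zeta$, because both sides are locally differences of finite subharmonic functions.

Let $P$ be the $n$th Chebyshev polynomial of $K$, with zeros $\zeta_l$. Put
$$F_i(s)=\int_{Y_i}\big(ns+\log M_n(K)-\log|P|\big)\,d\omega_s .$$
By the Bernstein–Walsh inequality, $F_i\ge0$. Since $\int\log|P|\,d\omega_s\ge n\log\operatorname{cap}K_s$, we have $\sum_iF_i(s)\le\log W_n(K)$. The identity above gives
$$F_i(s)=F_i(0)+nm_is-\sum_{\zeta_l\in Y_i}(s-g(\zeta_l))^+ .$$
Thus $F_i$ is concave and piecewise linear, with slopes in $nm_i+\mathbb Z$.

The right tangent line at $t/2$ lies above $F_i$, so it is nonnegative at $0$ and at $t$. Hence $F_i(t/2)\ge\frac t2\operatorname{dist}(nm_i,\mathbb Z)$. Summing over $i$,
$$\log W_n(K)\ge\frac t{2\pi}\sum_i\sin^2(\pi nm_i).$$
Since $0<m_i<1$, each sequence $\sin^2(\pi nm_i)$ has Cesàro limit $1/2$. ∎

**End of the proof of Theorem 3.** We may assume $\ell(K)<\infty$. Fix $t>0$.

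Any finitely many components of a compact set can be separated by a partition into relatively open compact subsets. So by Lemma 11, $\operatorname{supp}\omega_t$ meets only finitely many components of $K_t$. Each of these has positive $\omega_t$-measure and is therefore nondegenerate. Their union is a system with equilibrium measure $\omega_t$ and Green function $(g-t)^+$.

We can therefore choose $s\in(t,2t)$ such that $E=\{g\le s\}$ is a finite union of disjoint analytic Jordan regions, with $g_E=(g-s)^+$.

For every finite $X\subset K\cap\{g>s\}$, the set $E\cup X$ lies in $K_s$ and has the same capacity. By (1) and (16),
$$PW(E)+2\sum_{x\in K}(g(x)-s)^+\le2\ell(K).$$

For $r>s$ we have $K_r=E_{r-s}\cup\{x\in K:g(x)>r\}$, so
$$\nu_K(r)\le\nu_E(r-s)+\#\{x\in K:g(x)>r\}.$$
Integrating over $r>s$ gives
$$\int_s^\infty(\nu_K(r)-1)\,dr\le PW(E)+\sum_{x\in K}(g(x)-s)^+\le2\ell(K).$$
Letting $t\to0$ yields $PW(K)\le2\ell(K)$. ∎

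Corollary 4 follows from Theorems 2(b) and 3.
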